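# A short rounding proof that Graph Balancing has integrality gap at most 1.74

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jansen and Rohwedder proved, by an intricate local search, that the configuration LP for Graph Balancing has integrality gap at most 1.749. We give a short proof of the stronger bound 1.74. We modify a fractional orientation edge by edge with one explicit formula, and then round it with one integral flow. The proof also gives a polynomial-time 1.74-approximation algorithm, improving the ratio 1.75 of Ebenlendr, Krčál and Sgall.

## 1. Introduction

An instance of Graph Balancing is a multigraph $(V,E)$, possibly with loops, with weights $w_e>0$. An *orientation* assigns each edge to one of its ends. The *load* of a vertex is the total weight assigned to it, and $\mathrm{OPT}$ is the least possible maximum load. We write $\delta(v)$ for the set of edges incident to $v$. For a function $f$ on edges, $f(A)$ means $\sum_{e\in A}f_e$.

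For a target $\tau$, a *configuration* of $v$ is a set $C\subseteq\delta(v)$ with $w(C)\le\tau$. The *configuration LP* [2] has a variable $z_{v,C}\ge0$ for each configuration $C$ of each vertex $v$, and the constraints

$$\sum_{C}z_{v,C}\le 1\quad(v\in V),\qquad\qquad \sum_{v\in e}\ \sum_{C\ni e}z_{v,C}\ge1\quad(e\in E).$$

Let $\mathrm{OPT}^*$ be the least $\tau$ for which it is feasible. Its *integrality gap* is the supremum of $\mathrm{OPT}/\mathrm{OPT}^*$ over all instances.

### Previous results

Ebenlendr, Krčál and Sgall [3] gave a 1.75-approximation algorithm by rounding an LP whose integrality gap is exactly 1.75. No ratio below 1.5 is possible unless P = NP [1, 3], and the configuration LP has gap at least 1.5 (see [4]).

Jansen and Rohwedder [5] proved that the configuration LP has gap at most 1.749. Their proof uses a local search with two kinds of pending moves, a termination argument, and an amortized dual solution whose feasibility is checked in more than fifteen cases. The search is not known to run in polynomial time. To our knowledge, theirs is the only previous proof of a bound below 1.75, and 1.75 has remained the best approximation ratio; see [7] for a recent account.

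### What is new

**Theorem 1.** *Every instance of Graph Balancing satisfies $\mathrm{OPT}\le1.74\,\mathrm{OPT}^*$. Moreover, for rational weights, an orientation with maximum load at most $1.74\,\mathrm{OPT}$ can be found in polynomial time.*

The first statement implies the main theorem of [5]. The only outside fact used in its proof is the integrality of network flows.

We need only a few consequences of the configuration LP. For $\tau\ge\max_e w_e$, let $\mathrm{LP}(\tau)$ be the following system in variables $x_{e,v}\ge0$, one for each edge $e$ and each end $v$ of $e$. A loop has a single end.

$$\sum_{v\in e}x_{e,v}=1\qquad(e\in E),\tag{1}$$

$$\sum_{e\in\delta(v)}w_e\,x_{e,v}\le\tau\qquad(v\in V),\tag{2}$$

$$\sum_{e\in\delta(v):\ w_e>\tau/2}x_{e,v}\le1\qquad(v\in V),\tag{3}$$

$$x_{e,v}+x_{f,v}\le1\qquad(v\in V,\ \text{distinct } e,f\in\delta(v)\text{ with }w_e+w_f>\tau).\tag{4}$$

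**Theorem 2.** *If $\mathrm{LP}(\tau)$ is feasible, then there is an orientation with maximum load at most $1.74\,\tau$.*

Constraints (1)–(3) are from [3]. The pair constraints (4) are among those used by Schwartz and Yeheskel [6] for the problem with orientation costs. The plan of preprocessing a fractional solution and then applying Shmoys–Tardos rounding [8] is due to Wang and Sitters [9], who obtained the ratio $11/6$. It was extended in [6]. Both papers preprocess by fixing the edges whose fraction passes a threshold. Our new ingredients are the rescaling (5) below and its analysis.

## 2. The rounding lemma

A *fractional orientation* is a nonnegative vector satisfying (1). We use Shmoys–Tardos rounding in the following form.

**Lemma 3.** *Let $y$ be a fractional orientation. At each vertex $v$, list the edges with $y_{e,v}>0$ in any order. Then there is an orientation in which each vertex $v$ receives only edges from its list, and receives at most $\lceil\sum_{e\in P}y_{e,v}\rceil$ edges from each prefix $P$ of its list.*

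*Proof.* Build a network in which each edge of the multigraph is a node with supply 1. For a vertex $v$ with list $e_1,\dots,e_k$, add nodes $v_1,\dots,v_k$, and let $v_{k+1}$ denote a sink common to all vertices. For $1\le i\le k$, add an arc $e_i\to v_i$ of capacity 1 and an arc $v_i\to v_{i+1}$ of capacity $\lceil y_{e_1,v}+\dots+y_{e_i,v}\rceil$.

Sending $y_{e_i,v}$ along each arc $e_i\to v_i$ and on to the sink gives a feasible flow. All supplies and capacities are integers, so there is an integral feasible flow. Assign $e_i$ to $v$ if this flow uses $e_i\to v_i$. The capacities of the arcs $v_i\to v_{i+1}$ give the prefix bounds. ∎

## 3. Proof of Theorem 2

Scale the weights so that $\tau=1$. Then $w_e\le1$ for all $e$. Let $x$ be a solution of $\mathrm{LP}(1)$.

### Step 1: Rescale the fractions

Define a fractional orientation $y$ as follows. If $w_e\le0.46$, put $y_{e,v}=x_{e,v}$ at each end $v$. If $w_e>0.46$, choose an end $u$ with $x_{e,u}\ge1/2$, call it the *major end* of $e$, and put

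$$y_{e,u}=\min\left\{1,\ \ \frac{x_{e,u}-0.28}{0.44},\ \ \frac{w_e\,x_{e,u}-0.02}{0.44}\right\}.\tag{5}$$

This number lies in $[0,1]$, and it equals 1 if $e$ is a loop. If $e$ has another end $v$, call it the *minor end* and put $y_{e,v}=1-y_{e,u}$.

### Step 2: Split the weights

Fix a vertex $v$. Abbreviate $x_e=x_{e,v}$ and $y_e=y_{e,v}$, and let $D=\{e\in\delta(v):y_e>0\}$. For $e\in D$, split the weight as $w_e=c_e+r_e+d_e$, where

$$c_e=\min\{w_e,\,0.44\},\qquad r_e=w_ex_e-c_ey_e,\qquad d_e=w_e(1-x_e)-c_e(1-y_e).$$

We call these the *core*, the *reserve* and the *debt* of $e$ at $v$. By (2),

$$\sum_{e\in D}c_ey_e+r(D)\le1.\tag{6}$$

Thus the LP pays for the cores fractionally and for the reserves in full. Rounding the cores will cost at most 0.44, so the task is to control the debts.

Call $e\in D$ *risky* (at $v$) if $d_e>0.02$.

**Lemma 4.** *Every $e\in D$ has $r_e\ge0$. If $e$ is risky, then $w_e>0.46$ and*

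$$\text{(a)}\ \ r_e\ge0.02,\qquad\quad\text{(b)}\ \ x_e\ge0.28+0.44\,y_e,\qquad\quad\text{(c)}\ \ d_e\le0.28\,w_e.$$

*Proof.* We drop the subscript $e$. If $w\le0.46$, then $y=x$. Hence $r=(w-c)x\ge0$ and $d=(w-c)(1-x)\le0.02$, so the edge is not risky.

Now let $w>0.46$, so that $c=0.44$. If $v$ is the major end, then (a) and (b) follow directly from the third and second terms of (5), whether or not the edge is risky. If $v$ is the minor end, then, since $y>0$, the minimum in (5) is attained by the second or third term.

- If it is the third, then $0.44(1-y)=w(1-x)-0.02$. So $d=0.02$ and $r=w-0.46>0$, and the edge is not risky.
- If it is the second, then $0.44(1-y)=0.72-x$, which is (b) with equality. It follows that $r-d=(1-w)(1-2x)\ge0$. Also $r+d=w-0.44>0$. So $r>0$, and $r\ge d>0.02$ if the edge is risky.

Finally, (b) says that $1-x\le0.28+0.44(1-y)$. Together with $w\le1$, this gives $d=w(1-x)-0.44(1-y)\le0.28\,w$, which is (c). ∎

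By (b), constraints (3) and (4) carry over from $x$ to $y$ on risky edges:

$$\text{if $A$ is a set of risky edges and } x(A)\le1,\text{ then } y(A)\le1.\tag{7}$$

Indeed, this is trivial for $|A|\le1$. For $|A|\ge2$, summing (b) gives $0.44\,y(A)\le1-2\cdot0.28=0.44$.

### Step 3: Round

At each vertex $v$, define nested sets $B\subseteq K\subseteq H\subseteq D$ by

$$B=\{e\in D: e\text{ is risky and }w_e>1/2\},\qquad K=\{e\in D: e\text{ is risky}\},\qquad H=\{e\in D:w_e>0.44\}.$$

List $B$ first, then $K\setminus B$, and then $D\setminus K$ in order of nonincreasing weight. The sets $B$, $K$ and $H$ are prefixes of this list, and the cores are nonincreasing along it.

Apply Lemma 3 to $y$ and these lists.

### Step 4: Bound the load

Fix $v$, and let $S\subseteq D$ be the set of edges it receives. Each set $P_s=\{e\in D:c_e>s\}$ is a prefix, so

$$c(S)=\int_0^{0.44}|S\cap P_s|\,\mathrm ds\ \le\ \int_0^{0.44}\bigl(y(P_s)+1\bigr)\,\mathrm ds\ =\ \sum_{e\in D}c_ey_e+0.44 .$$

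Together with (6), this gives

$$w(S)=c(S)+r(S)+d(S)\ \le\ 1.44+d(S)-r(D\setminus S).$$

It remains to prove

$$d(S)-r(D\setminus S)\le0.30.\tag{8}$$

All reserves are nonnegative, and edges outside $H$ have debt 0. So we may assume that $S\cap H$ is nonempty. Let $e$ be its first edge in the list. We make two observations.

1. *We have $|S\cap H|\le3$.* Indeed, (6) gives $y(H)\le1/0.44<3$, and $H$ is a prefix.
2. *Every $f\in S\setminus\{e\}$ has $d_f\le0.04$.* By (3) and (7), $y(B)\le1$. So $S$ contains at most one edge of the prefix $B$, and that edge can only be $e$. Hence either $f$ is not risky, or $w_f\le1/2$ and (a) gives $d_f\le0.5-0.44-0.02=0.04$.

If $d_e\le0.22$, then $d(S)\le0.22+2\cdot0.04=0.30$, and (8) holds.

So suppose that $d_e>0.22$. Then $e$ is risky, and (c) gives

$$d_e\le0.28,\qquad w_e>\frac{0.22}{0.28}>0.78,\qquad r_e=w_e-0.44-d_e\ \ge\ 0.72\,w_e-0.44\ >\ 0.12 .$$

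Now (6) gives $0.44\,y(H)\le1-r_e<0.88$, so $|S\cap H|\le2$. If $e$ is the only risky edge in $S$, then $d(S)\le0.28+0.02=0.30$, and (8) holds.

Otherwise $S\cap H=\{e,f\}$, where $f$ is another risky edge. Since $w_e+w_f>0.78+0.46>1$, constraint (4) and (7) give $y_e+y_f\le1$. But $v$ receives two edges of the prefix $K$, so $y(K)>1$. There is therefore a third risky edge $g$. It is not in $S$, and $r_g\ge0.02$ by (a). Thus

$$d(S)-r(D\setminus S)\ \le\ 0.28+0.04-0.02\ =\ 0.30 .$$

This proves (8), so every load is at most $1.44+0.30=1.74$. ∎

## 4. Proof of Theorem 1

**The integrality gap.** Let $z$ be a solution of the configuration LP for $\tau=\mathrm{OPT}^*$. Every edge lies in some configuration, so $\tau\ge\max_ew_e$. Put $x_{e,v}=\sum_{C\ni e}z_{v,C}$.

A configuration has weight at most $\tau$. In particular, it contains at most one edge heavier than $\tau/2$, and at most one edge of any pair whose total weight exceeds $\tau$. Since $\sum_Cz_{v,C}\le1$, the vector $x$ satisfies (2)–(4).

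Also $\sum_{v\in e}x_{e,v}\ge1$ for every edge. Decrease entries of $x$ until (1) holds, which preserves (2)–(4). Theorem 2 now gives $\mathrm{OPT}\le1.74\,\mathrm{OPT}^*$.

**The algorithm.** Scale the weights to integers. The system $\mathrm{LP}(\tau)$ has polynomial size, and increasing $\tau$ only relaxes it. An optimal orientation is a solution for the integer $\tau=\mathrm{OPT}$. By binary search, find the least integer $\tau\in[\max_ew_e,\,w(E)]$ for which $\mathrm{LP}(\tau)$ is feasible, together with a solution. Then $\tau\le\mathrm{OPT}$.

The rounding in Section 3 evaluates (5), sorts the edges at each vertex, and computes one integral flow. It therefore runs in polynomial time, and it returns an orientation with maximum load at most $1.74\,\tau\le1.74\,\mathrm{OPT}$. ∎
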